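\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\ser}[1]{(\!(#1)\!)}
\newcommand{\detp}{\operatorname{det}^{+}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A matrix Szeg\H{o} inequality on ordered groups\\ and the Determinant Conjecture for Thompson's group $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}
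\maketitle

\begin{abstract}
We prove L\"uck's Determinant Conjecture for every group that has a two-sided invariant order with cyclic convex jumps. This covers Thompson's group $F$ and all groups of increasing piecewise linear homeomorphisms of an interval. The result follows from a matrix inequality of Szeg\H{o} type. Along the way we show that every matrix over the complex group algebra of a virtually locally indicable group is of determinant class. For these groups, this answers L\"uck's question on twisted $L^2$-torsion.
\end{abstract}

\section{Historical background and motivation}

Szeg\H{o}'s theorem expresses the geometric mean of a weight $w$ on the unit circle $\mathbb T$ as a prediction error:
\begin{equation}\label{szego}
\exp\int_{\mathbb T}\log w\,\frac{d\theta}{2\pi}=\inf_{Q(0)=1}\int_{\mathbb T}|Q|^2w\,\frac{d\theta}{2\pi},
\end{equation}
where $Q$ runs over polynomials. If $w=|f|^2$ for a Laurent polynomial $f$, the right-hand side is at least $|c(f)|^2$, where $c(f)$ is the lowest nonzero coefficient of $f$. Hence a nonsingular matrix $T$ of Laurent polynomials satisfies
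\begin{equation}\label{mahler}
\exp\int_{\mathbb T}\log|\det T|\,\frac{d\theta}{2\pi}\geq|c(\det T)|.
\end{equation}
The left-hand side is therefore positive, and it is at least $1$ when $T$ has integer coefficients. Helson and Lowdenslager \cite{HL} extended \eqref{szego} to matrix weights and to ordered lattices. Arveson \cite{Arveson} and Labuschagne \cite{Labuschagne} extended it to subdiagonal algebras.

Laurent polynomials form the group ring of $\Z$. For a matrix $T$ over the group ring of an arbitrary group $G$, the left-hand side of \eqref{mahler} becomes the Fuglede--Kadison determinant $\detp(T)$. Each of the two consequences of \eqref{mahler} then becomes a problem.

The first is the \emph{Determinant Conjecture} \cite[Conjecture 13.2]{LuckBook}, which asserts that $\detp(T)\geq1$ for every matrix $T$ over $\Z G$. It implies that the $L^2$-torsion of a finite $L^2$-acyclic complex is defined and homotopy invariant. It was proved for residually finite groups by L\"uck \cite{Luck94}, for a larger class by Schick \cite{Schick}, and for sofic groups by Elek and Szab\'o \cite{ES}. These proofs approximate $T$ by finite integer matrices. As far as we know, neither soficity nor the Determinant Conjecture has been established for Thompson's group $F$.

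The second problem is to decide when a matrix over $\C G$ is of \emph{determinant class}, that is, satisfies $\detp(T)>0$. Soficity does not help here. L\"uck \cite{LuckTwist} asked whether determinant class survives twisting by a finite-dimensional representation, which introduces complex coefficients. Positive answers are known for representations of residually finite groups that factor through $\Z^d$ \cite{LuckTwist,Liu}, and for the torsion of irreducible $3$-manifolds \cite{Duan}.

Section~4 parallels the treatment of the matrix Szeg\H{o} theorem by Derevyagin, Holtz, Khrushchev and Tyaglov \cite{DHKT}. They never factor the weight. They work with the prediction error matrices of the orthogonal polynomials, which are minimal in the Loewner ordering, and then pass to $\tr\log$. This scheme still works when the coefficients come from the von Neumann algebra of a subgroup, where it reproves a known Jensen inequality. We apply that inequality along a chain of subgroups. That the process stops follows from an induction due to Hughes \cite{Hughes}, in the form developed in \cite{DHS,JL}.

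One more ingredient is needed for \eqref{mahler}. The Dieudonn\'e determinant of a matrix over a noncommutative group ring is a fraction, and its poles could spoil the inequality. We show by a Euclidean algorithm that the poles cancel. The closest results we know are Kielak's theorem that such a determinant has a genuine Newton polytope \cite{Kielak}, and Samuel's theorem that Laurent series over a Euclidean ring form a Euclidean ring \cite{Samuel}.

\section{Main results}

All groups are countable. This is no loss, since a matrix involves finitely many group elements. Let $\cN(G)$ be the group von Neumann algebra, and let $\tr$ be the unnormalized trace on matrices over it. For an $m\times n$ matrix $T$ over $\C G$, let $\mu$ be the spectral measure of $|T|=(T^*T)^{1/2}$ with respect to $\tr$. Then
\[
\detp(T)=\exp\int_{(0,\infty)}\log s\,d\mu(s).
\]
A group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$. Torsion-free one-relator groups are examples \cite{Brodskii}.

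\bigskip\noindent
{\bf Theorem A.} If $G$ has a locally indicable subgroup of finite index, then every matrix over $\C G$ is of determinant class.
\bigskip

Twisting by a representation $\rho$ replaces $\sum T_g\,g$ by $\sum(T_g\otimes\rho(g))\,g$. So for these groups every twisted chain complex of a finite free $G$-complex is of determinant class. Twisting also preserves $L^2$-acyclicity \cite{KS}. Hence the twisted $L^2$-torsion of a finite $L^2$-acyclic complex is defined for every $\rho$.

\vskip 1mm\noindent
{\bf Remark.} Some hypothesis on $G$ is necessary. Over the lamplighter group there is a self-adjoint $T$ whose eigenvalues are dense in an interval \cite{GZ}. By Baire's theorem, $T-\lambda$ is not of determinant class for generic $\lambda$ in that interval.
\vskip 2mm

An \emph{ordered group} is a group with a total order invariant under left and right multiplication. Such a group is locally indicable, and its convex subgroups form a chain. A \emph{jump} is a pair $H^-\subsetneq H^+$ of convex subgroups with none in between. The group $H^-$ is normal in $H^+$, and each $g\neq1$ lies in $H^+\setminus H^-$ for exactly one jump. We say that $G$ has \emph{cyclic jumps} if every $H^+/H^-$ is cyclic.

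The series $\sum r_gg$ with well-ordered support form the Malcev--Neumann division ring $\C\ser G$. Let $c(r)$ be the coefficient of $r\ne0$ at the least element of its support. Since $c$ is multiplicative, it is defined on the Dieudonn\'e determinant $\Det T$ of an invertible matrix $T$.

\bigskip\noindent
{\bf Theorem B.} Let $G$ be an ordered group with cyclic jumps. If a square matrix $T$ over $\C G$ is invertible over $\C\ser G$, then
\begin{equation}\label{main}
\detp(T)\geq|c(\Det T)|.
\end{equation}
If in addition $T$ has entries in $\Z G$, then $c(\Det T)$ is a nonzero integer. Consequently, $G$ satisfies the Determinant Conjecture.

\bigskip\noindent
{\bf Corollary C.} Every group of increasing piecewise linear homeomorphisms of $[0,1]$ satisfies the Determinant Conjecture. In particular, Thompson's group $F$ does.
\bigskip

For $1\times1$ matrices, \eqref{main} is the Jensen inequality of \cite{Arveson,Labuschagne}. We do not prove the Determinant Conjecture for all ordered groups, nor for all locally indicable groups.

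\section{Operator preliminaries}

Let $\cU(G)$ be the algebra of operators affiliated with $\cN(G)$, and put
\[
\cL(G)=\{x\in\cU(G):\tr\log(1+|x|)<\infty\}.
\]
For a square matrix $X$ over $\cL(G)$, set $\Delta(X)=\exp\tr\log|X|\in[0,\infty)$. Thus $\Delta(X)=\detp(X)$ for an injective matrix over $\C G$. These quantities do not change when $G$ is enlarged.

\begin{proposition}[{\cite[\S2]{HS}}]\label{HSprop}
The set $\cL(G)$ is a $*$-algebra. On square matrices over it, $\Delta$ is multiplicative and $\Delta(X^*)=\Delta(X)$. The determinant of a block triangular matrix is the product of those of its diagonal blocks. A matrix $X$ is invertible over $\cL(G)$ if and only if $\Delta(X)>0$.
\end{proposition}

Let $D(G)$ be the smallest subring of $\cU(G)$ that contains $\C G$ and is closed under taking those inverses that exist in $\cU(G)$.

\begin{theorem}[\cite{JL}]\label{JLthm}
If $G$ is locally indicable, then $D(G)$ is a division ring.
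\end{theorem}

Elements $g_i$ from distinct left cosets of a subgroup $N$ are right linearly independent over $\cU(N)$. Indeed, right multiplication by $(1+\sum x_i^*x_i)^{-1/2}$ turns a relation $\sum g_ix_i=0$ into one with bounded coefficients.

Let $H$ be locally indicable and let $\varphi:H\to\Z$ be a nonzero homomorphism with kernel $N$. Choose $t$ so that $\varphi(t)$ is the positive generator of $\varphi(H)$. By the preceding remark,
\[
S=\bigoplus_{k\in\Z}t^kD(N)
\]
is a skew Laurent polynomial ring. It is left and right Euclidean for the \emph{degree}, by which we mean the highest exponent minus the lowest. Its division ring of fractions is $D(H)$. So every $r\in D(H)$ expands as a Laurent series $\sum_{k\geq k_0}r_k$ with $r_k\in t^kD(N)$. We call the $r_k$ the \emph{components} of $r$. The first nonzero one is the \emph{lowest component}.

The next lemma reduces both theorems to invertible matrices.

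\begin{lemma}\label{minor}
Let $G$ be locally indicable and let $T\neq0$ be a matrix over $\C G$. Then $T$ has a square submatrix $T'$ that is invertible over $D(G)$ and satisfies $\detp(T)\geq\Delta(T')$.
\end{lemma}
\begin{proof}
Let $k$ be the rank of $T$ over $D(G)$, and let $T'$ be an invertible $k\times k$ submatrix. Since $D(G)\subset\cU(G)$, the range of $T$ has von Neumann dimension $k$. In terms of generalized singular values \cite{FK}, this gives $\log\detp(T)=\int_0^k\log s_x(T)\,dx$. Since $T'$ is a compression of $T$, we have $s_x(T')\leq s_x(T)$.
\end{proof}

\section{Szeg\H{o}'s theorem with operator coefficients}

In this section $H=N\rtimes\langle t\rangle$ with $t$ of infinite order. Put $M=M_n(\cN(N))$, and let $\Phi:M_n(\cN(H))\to M$ be the trace-preserving conditional expectation. We write $\succeq$ for the Loewner ordering.

Let $W=\sum_{|k|\leq d}t^kW_k$, with $W_k\in M$, be positive and invertible. Form the Toeplitz matrices
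\[
W^{(m)}=\bigl(\Phi(t^{-i}Wt^j)\bigr)_{0\leq i,j\leq m}.
\]
For $Q=\sum_{j=0}^mt^jQ_j$ with $Q_j\in M$, the value of $W^{(m)}$ on the column $(Q_j)$ is $\Phi(Q^*WQ)$. So the spectra of $W$ and of all $W^{(m)}$ lie in one compact subinterval of $(0,\infty)$. Let $E_m\in M$ be the Schur complement of the block $1\leq i,j\leq m$. Completing the square shows that
\begin{equation}\label{Em}
E_m=\min\{\Phi(Q^*WQ):Q_0=1\},
\end{equation}
where the minimum is taken in the Loewner ordering. This is the prediction error matrix of \cite[\S9]{DHKT}.

\begin{theorem}\label{szegoop}
We have $\Delta(W)=\lim_m\Delta(E_m)$.
\end{theorem}
\begin{proof}
The block $1\leq i,j\leq m$ is $W^{(m-1)}$ conjugated entrywise by $t$. Hence $\Delta(W^{(m)})=\Delta(E_0)\cdots\Delta(E_m)$. For $pd\leq i\leq m-pd$, the $i$th diagonal entry of $(W^{(m)})^p$ is $\Phi(t^{-i}W^pt^i)$. Therefore
\[
\frac1{m+1}\tr (W^{(m)})^p\longrightarrow\tr W^p\qquad(p=0,1,\dots).
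\]
Approximating the logarithm by polynomials, we get $\frac1{m+1}\sum_{i\le m}\log\Delta(E_i)\to\log\Delta(W)$. By \eqref{Em} the $E_m$ decrease, so the sequence $\log\Delta(E_m)$ has the same limit as its means.
\end{proof}

\begin{corollary}\label{jensen}
If $X=\sum_{k=0}^dt^kX_k$ with $X_k\in M_n(\cL(N))$, then $\Delta(X)\geq\Delta(X_0)$.
\end{corollary}
\begin{proof}
The matrix $b=(1+\sum X_k^*X_k)^{-1/2}$ has $\Delta(b)>0$, and each $X_kb$ is bounded. Replacing $X$ by $Xb$, we may assume that $X_k\in M$. Take $W=X^*X+\varepsilon$. If $Q_0=1$, the constant term of $XQ$ is $X_0$, so $\Phi(Q^*WQ)\succeq X_0^*X_0$. Thus $E_m\succeq X_0^*X_0$, and Theorem~\ref{szegoop} gives $\Delta(X^*X+\varepsilon)\geq\Delta(X_0)^2$. Let $\varepsilon\to0$.
\end{proof}

Both statements are known in other forms \cite{Arveson,Labuschagne,LiThom}. What matters below is that the coefficients may be unbounded.

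\section{Rational expressions}

Let $G$ be locally indicable. This section is a version of the induction of \cite{Hughes,DHS,JL}, included for completeness.

We define \emph{terms} and \emph{sums}, and their values in $D(G)$, recursively. A term is a formal word
\[
\pi=z\,u_1^{-1}\cdots u_m^{-1}g,\qquad z\in\C^\times,\ g\in G,\ m\geq0,
\]
in which the $u_i$ are previously defined sums with nonzero values. A sum is a finite list $u=\pi_1+\dots+\pi_l$ of terms. Their \emph{ranks} are the ordinals
\[
|\pi|=\omega^{|u_1|}\oplus\dots\oplus\omega^{|u_m|},\qquad |u|=\omega^{|\pi_1|}\oplus\dots\oplus\omega^{|\pi_l|},
\]
where $\oplus$ is the natural sum. All ranks are below $\varepsilon_0$, so a sum that is inverted inside $u$ has smaller rank than $u$. Recall that $\oplus$ is strictly monotone, and that a finite natural sum of ordinals below $\omega^\alpha$ is below $\omega^\alpha$.

Conjugating all group elements of a sum by $g$ conjugates its value and preserves its rank. So group elements can be moved to the right, and a product of terms is a term whose rank is the natural sum of their ranks. It follows that every $r\in D(G)$ is the value of a sum. Let $o(r)$ be the least rank of such a sum. It does not change when $r$ is multiplied by an element of $G$ on either side.

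A sum is \emph{normalized} if its first term has $g=1$ and all sums inverted inside it are normalized. Working from the inside out, we can rewrite any nonempty sum as a group element times a normalized sum of the same rank.

\begin{lemma}\label{rank}
Let $u$ be a normalized sum all of whose group elements lie in $H$, and let $\varphi:H\to\Z$ be nonzero. Every component of the value of $u$ is the value of a sum of rank at most $|u|$. The rank can be taken smaller than $|u|$ unless all group elements of $u$ lie in $\ker\varphi$.
\end{lemma}
\begin{proof}
Call a sum \emph{flat} if all its group elements lie in $\ker\varphi$. We use induction on $|u|$.

Let $w$ be a sum inverted in a term of $u$, and suppose that $w$ is not flat. Its components are values of sums of rank below $|w|$. By the geometric series, each component of $w^{-1}$ is a finite sum of products of components of $w$ and of the inverse of the lowest one. After multiplying out, each product is a sum of terms in which all inverted sums have rank below $|w|$. These terms have rank below $\omega^{|w|}$.

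Now let $\pi=zu_1^{-1}\cdots u_m^{-1}g$ be a term of $u$. If all $u_i$ are flat, then $\pi$ has a single component, which belongs to the value $\varphi(g)$. Otherwise, by the previous paragraph, each component of $\pi$ is a finite sum of terms of rank below $|\pi|$.

So each term $\pi$ contributes to a given component of $u$ either itself or finitely many terms of smaller rank, possibly none. The resulting sum has rank at most $|u|$. Equality requires that all inverted sums be flat and that all terms have the same $\varphi(g)$. Since the first term has $g=1$, the sum $u$ is then flat.
\end{proof}

\section{The determinant class theorem}

Let $H=N\rtimes\langle t\rangle$ be locally indicable. Put $R=D(N)\cap\cL(N)$ and $R[t]=\bigoplus_{k\geq0}t^kR$. Let $\cA\subset D(H)$ be the set of elements
\[
r=\gamma A^{-1}\beta,
\]
where $\gamma$ is a row, $\beta$ is a column and $A$ is a square matrix over $R[t]$, and the constant term $A_0$ is invertible over $R$. Such an $A$ is invertible over power series, hence over $D(H)$. Put $\cA'=\bigcup_{k\geq0}\cA t^{-k}$.

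\begin{lemma}\label{realize}
The set $\cA'$ is a ring, and $\C H\subset\cA'\subset\cL(H)$. If the lowest component of $r\in\cA'\setminus\{0\}$ is invertible in $\cL(H)$, then $r^{-1}\in\cA'$.
\end{lemma}
\begin{proof}
Block diagonal matrices realize sums, and
\[
\gamma A^{-1}\beta\,\gamma'A'^{-1}\beta'=(\gamma\ \ 0)\begin{pmatrix}A&-\beta\gamma'\\0&A'\end{pmatrix}^{-1}\begin{pmatrix}0\\ \beta'\end{pmatrix}.
\]
So $\cA$ is a ring containing $R[t]$. It is invariant under conjugation by $t$, so $\cA'$ is a ring too. Corollary~\ref{jensen} gives $\Delta(A)\geq\Delta(A_0)>0$. Hence $A^{-1}$ has entries in $\cL(H)$, and $\cA'\subset\cL(H)$.

Let $r=\gamma A^{-1}\beta\in\cA$, and put $x=A_0^{-1}\beta_0$. The constant term of $r$ is $r_0=\gamma_0x\in R$. We have $\beta-Ax=\beta't$ with $\beta'$ over $R[t]$, so $r=\gamma x+\gamma A^{-1}\beta't$. If $r_0=0$, then $\gamma x\in R[t]\,t$, and so $rt^{-1}\in\cA$.

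In proving the last claim we may therefore assume that $r\in\cA$ and that $r_0$ is invertible in $R$. Then the matrix
$\left(\begin{smallmatrix}A&\beta\\-\gamma&0\end{smallmatrix}\right)$
has a constant term that is invertible over $R$. The lower right entry of its inverse is $r^{-1}$.
\end{proof}

\begin{theorem}\label{DinL}
If $G$ is locally indicable, then $D(G)\subset\cL(G)$. Thus $\Delta$ is a homomorphism from $D(G)^\times$ to $(0,\infty)$, and $\Delta(T)=\Delta(\Det T)$ for every invertible matrix $T$ over $D(G)$.
\end{theorem}
\begin{proof}
We show by induction on $|u|$ that a nonzero value of a sum $u$ is invertible in $\cL(G)$. We may assume that $u$ is normalized. Let $H$ be generated by its group elements. If $H=1$, the value is a scalar.

Otherwise choose a surjection $\varphi:H\to\Z$. Consider $u$ and all sums inverted inside it, at any depth. By Lemma~\ref{rank}, the lowest component of each of them is the value of a sum of rank below $|u|$. By induction it is invertible in $\cL(G)$. Now apply Lemma~\ref{realize} from the inside out. It shows that the value of each of these sums, and its inverse, lies in $\cA'\subset\cL(G)$.

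The last claim follows from Gaussian elimination and Proposition~\ref{HSprop}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Restriction to a subgroup of index $d$ turns $T$ into a matrix over that subgroup with determinant $\detp(T)^d$ \cite[Theorem 3.14]{LuckBook}. So we may assume that $G$ is locally indicable. Now combine Lemma~\ref{minor} and Theorem~\ref{DinL}.
\end{proof}

\section{Series on ordered groups}

From now on $G$ is an ordered group with cyclic jumps. We first adjoin a supply of variables, which will be used in Lemma~\ref{generic}.

Let $\Lambda$ be the free abelian group with basis $\lambda_{g,n}$, where $g\in G$ and $n\in\mathbb N$. Put $\Gamma=\Lambda\rtimes G$, with $h\lambda_{g,n}h^{-1}=\lambda_{hg,n}$. Order the basis lexicographically, and order $\Lambda$ by the sign of the exponent of the largest basis element that occurs. Order $\Gamma$ by first comparing images in $G$. Then $\Gamma$ is an ordered group.

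A \emph{level} is a pair $(K^-,K^+)=(\Lambda H^-,\Lambda H^+)$, where $H^-\subset H^+$ is a jump of $G$. Levels are totally ordered by inclusion, and conjugation permutes them. At each level we fix a positive $t\in G$ that generates $K^+$ modulo $K^-$.

A division ring generated by $\C\Gamma$ is \emph{Hughes-free} if the following holds for every finitely generated subgroup $N\rtimes\langle s\rangle$ with $s\ne1$: the powers of $s$ are linearly independent over the division subring generated by $\C N$. Any two such division rings are isomorphic over $\C\Gamma$ \cite{Hughes}. We saw in Section~3 that $D(\Gamma)$ is Hughes-free. So is the division subring of $\C\ser\Gamma$ generated by $\C\Gamma$, as one sees by comparing supports. We identify the two.

We write $r|_X$ for the part of a series $r$ supported in a set $X$, and $K^h=hKh^{-1}$. For related expansions see \cite{Grater}.

\begin{lemma}\label{restrict}
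Let $K$ be a convex subgroup of $\Gamma$ and let $g\in\Gamma$. For $r,s\in\C\ser\Gamma$,
\begin{equation}\label{product}
(rs)|_{gK}=\sum_{hK\in\Gamma/K}r|_{gKh^{-1}}\;s|_{hK},
\end{equation}
and only finitely many summands are nonzero. If $r\in D(\Gamma)$, then $r|_{gK}\in gD(K)$.
\end{lemma}
\begin{proof}
For $y\in hK$ we have $xy\in gK$ exactly when $x\in gKh^{-1}$. As $hK$ increases, the convex set $gKh^{-1}$ strictly decreases. Both supports are well ordered, so the sum is finite.

Consider the series that have the second property for all convex $K$ and all $g$. Since $gKh^{-1}=gh^{-1}K^h$, formula \eqref{product} shows that they form a ring. This ring contains $\C\Gamma$. Let $r\neq0$ belong to it, and put $s=r^{-1}$ and $x=\min\supp r$. For $h\in\supp s$, formula \eqref{product} with $g=xh$ reads
\[
r|_{xK^h}\;s|_{hK}=1|_{gK}-\sum_{h'K<hK}r|_{gKh'^{-1}}\;s|_{h'K}.
\]
The factor $r|_{xK^h}$ is a nonzero element of $xD(K^h)$. Transfinite induction on $hK$ gives $s|_{hK}\in hD(K)$. So the ring is closed under inverses, and it contains $D(\Gamma)$.
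\end{proof}

For $r\in D(\Gamma)^\times$ with $x=\min\supp r$, define the \emph{leading part}
\[
\ell_K(r)=x^{-1}\,r|_{xK}\in D(K)^\times.
\]
If $y=\min\supp s$, then \eqref{product} gives
\begin{equation}\label{lead}
\ell_K(rs)=y^{-1}\ell_{K^y}(r)\,y\;\ell_K(s).
\end{equation}

Let $H\subset K^+$ and $H\not\subset K^-$, and let $\varphi$ be the map $H\to K^+/K^-=\Z$. The components of an element of $D(H)$ are its restrictions to the cosets $t^kK^-$. Indeed, both expansions are ring homomorphisms, and they agree on Laurent polynomials.

\begin{lemma}\label{descent}
Let $r\in D(\Gamma)$ and $r\notin\Gamma D(\Lambda)$. Then there is a level such that $r\in\Gamma D(K^+)$ and every nonzero restriction $r'$ of $r$ to a coset of $K^-$ has $o(r')<o(r)$. In particular, there are at least two such restrictions.
\end{lemma}
\begin{proof}
Write $r$ as a group element times the value of a normalized sum of rank $o(r)$. The group $H$ generated by the elements of this sum is not contained in $\Lambda$. Take the level of its highest generator, so that $H\subset K^+$ and $H\not\subset K^-$, and apply Lemma~\ref{rank}.
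\end{proof}

Fix a level, and let $S=\bigoplus_kt^kD(K^-)$. A \emph{prime} of this level is an isomorphism class of simple right $S$-modules. Each prime $P$ has the form $S/pS$ with $p$ irreducible, and its dimension over $D(K^-)$ is $\deg p$. For nonzero $f\in S$, let $m_P(f)$ be the multiplicity of $P$ among the composition factors of $S/fS$. This extends to a homomorphism $m_P:D(K^+)^\times\to\Z$.

By Theorem~\ref{DinL} and \eqref{lead}, the \emph{Szeg\H{o} defect}
\[
\delta(a)=\log\Delta(a)-\log\Delta(\ell_{K^-}(a))
\]
is a homomorphism $D(K^+)^\times\to\mathbb R$. It vanishes on the units of $S$.

\begin{lemma}\label{defect}
For irreducible $p$, the number $\delta(P):=\delta(p)$ depends only on $P=S/pS$, and it is nonnegative. Moreover, $\delta=\sum_P\delta(P)\,m_P$.
\end{lemma}
\begin{proof}
Nonnegativity is Corollary~\ref{jensen}, which applies because $D(K^-)\subset\cL(K^-)$. Suppose that $S/p'S\cong S/pS$ by $1\mapsto u$. Then $pS+uS=S$ and $\{x\in S:ux\in pS\}=p'S$. Euclid's algorithm gives a product $V$ of elementary matrices with $(p\ \ u)V=(e\ \ 0)$, where $e$ is a unit. The second column of $V$ generates the kernel of $(p\ \ u)$, so $V_{22}S=p'S$. Applying $\delta\circ\Det$ to
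\[
\begin{pmatrix}p&u\\0&1\end{pmatrix}V=\begin{pmatrix}e&0\\ *&V_{22}\end{pmatrix}
\]
gives $\delta(p)=\delta(p')$. The last formula follows by factoring into irreducibles.
\end{proof}

For a prime $P$ of the level $(K^-,K^+)$ and $r\in D(\Gamma)^\times$, put $n_P(r)=m_P(\ell_{K^+}(r))$.

Suppose that $r\in\Gamma D(K^+)$ for some level, and let $r_0$ be its lowest nonzero restriction to a coset of $K^-$. The definitions give three facts:
\begin{equation}\label{three}
\begin{aligned}
&n_P(r)=0&&\text{if $P$ lies above this level},\\
&n_P(r_0)=0&&\text{if $P$ lies at or above this level},\\
&n_P(r)=n_P(r_0)&&\text{if $P$ lies below this level}.
\end{aligned}
\end{equation}
In the first two cases the leading part is a unit of the relevant ring $S$.

\begin{proposition}\label{formula}
For $r\in D(\Gamma)^\times$, only finitely many of the numbers $n_P(r)$, over all levels, are nonzero, and
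\[
\log\Delta(r)=\log\Delta(\ell_\Lambda(r))+\sum_P\delta(P)\,n_P(r).
\]
\end{proposition}
\begin{proof}
If $r\in\Gamma D(\Lambda)$, then all $n_P(r)$ vanish and the formula is clear. Otherwise take the level given by Lemma~\ref{descent}. By Lemma~\ref{defect}, $\log\Delta(r)-\log\Delta(r_0)$ is the sum of $\delta(P)n_P(r)$ over the primes of that level. Also $\ell_\Lambda(r)=\ell_\Lambda(r_0)$. Now use \eqref{three} and induction on $o(r)$.
\end{proof}

\section{The Euclidean algorithm}

Conjugation by $\Gamma$ permutes the primes, and it preserves their dimensions and defects. Fix one orbit $\cP$, which may involve infinitely many levels, and define
\[
v(r)=v_{\cP}(r)=\sum_{P\in\cP}n_P(r).
\]
By \eqref{lead} and the invariance of $\cP$, the map $v:D(\Gamma)^\times\to\Z$ is a homomorphism. We want to show that $v(\Det T)\geq0$ for invertible matrices $T$ with entries in $\C\Gamma$.

At a given level, let $m$ be the sum of the $m_P$ over the primes $P\in\cP$ of that level. By \eqref{three}, if $r\in D(K^+)^\times$ has lowest component $r_0$, then
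\begin{equation}\label{vstep}
v(r)=m(r)+v(r_0).
\end{equation}

For $a\in D(K^+)$, the right module $aS+S$ is principal. So we can write
\begin{equation}\label{lowest}
a=b^{-1}a',\qquad a',b\in S,\qquad a'S+bS=S,
\end{equation}
and then $(aS+S)/S\cong S/bS$. Call $a$ \emph{integral} if this module has no composition factor in $\cP$, that is, if $m(b)=0$. A nonzero integral element has $m(a)\geq0$.

The integral elements form a ring containing $S$. For sums this is clear. For products, $a_1a_2S+S$ lies in $a_1(a_2S+S)+S$, and the quotient of the latter by $a_1S+S$ is a quotient of $(a_2S+S)/S$.

\begin{definition}
Let $\cR$ be the set of $r\in D(\Gamma)$ such that $g^{-1}r|_{gK^+}$ is integral for every level and every $g\in\Gamma$.
\end{definition}

By \eqref{product} and the invariance of $\cP$, the set $\cR$ is a ring. It contains $\C\Gamma$ and $\Gamma D(\Lambda)$, and $v\geq0$ on $\cR\setminus\{0\}$. An element of $D(K^+)$ belongs to $\cR$ if and only if it is integral at that level and all its components belong to $\cR$.

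The next lemma removes zeros without changing poles.

\begin{lemma}\label{generic}
Let $a\in D(K^+)^\times$ be written as in \eqref{lowest}. There is $\lambda\in\Lambda$ such that $m(a-t^\nu\lambda)=-m(b)$ for all integers $\nu$ with $|\nu|$ large.
\end{lemma}
\begin{proof}
The coefficients of $a'$ and $b$ are supported in a finitely generated subgroup. Choose $n$ such that no $\lambda_{g,n}$ occurs in that subgroup, and put $\lambda=\lambda_{1,n}$. Then $a-t^\nu\lambda=b^{-1}f$, where $f=a'-bt^\nu\lambda$. The degree of $f$ tends to infinity with $|\nu|$, while all primes in $\cP$ have the same dimension. So it suffices to prove that $f$ is irreducible.

For $I\subset\Z$, let $L_I$ be the subgroup of $K^-$ generated by $H^-$ and all basis elements of $\Lambda$, except the $\lambda_{g,n}$ with $g\in t^{-i}H^-$ and $i\notin I$. Put $D_I=D(K^-)\cap\C\ser{L_I}$. These are division rings with $D_I\cap D_J=D_{I\cap J}$, and each element of $D(K^-)$ lies in $D_I$ for some finite $I$. The automorphism $\sigma(x)=t^{-1}xt$ maps $D_I$ onto $D_{I+1}$.

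Write all coefficients on the right of the powers of $t$. Those of $a'$ and $bt^\nu$ lie in $D_\emptyset$, and those of $f$ lie in $D_{\{0\}}$. After multiplying $a'$ and $b$ on the left by a power of $t$, we may assume that the lowest exponent of $f$ is $0$.

Suppose that $f$ is reducible. Then $f=uw$, where
\[
u=\sum_{k=0}^dt^ku_k,\qquad w=\sum_{l=0}^et^lw_l,\qquad d,e\geq1,\quad u_d=1,\quad u_0,w_0,w_e\neq0.
\]
Let $I$ be the smallest set such that all $u_k$ lie in $D_I$. It is finite, and the corresponding set for $ut^l=\sum t^{k+l}\sigma^l(u_k)$ is $I+l$. Let $U$ be the right $D(K^-)$-span of $u,ut,\dots,ut^e$. Note that $f=\sum ut^lw_l$. We use the fact that a linear system over a division ring that is solvable over an extension is already solvable over that ring.

Since $w_0\neq0$, the space $U$ is spanned by $f,ut,\dots,ut^e$. Its only element of the form $t^d+{}$lower terms is $u$. Hence
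\[
I\subset\{0\}\cup(I+1)\cup\dots\cup(I+e).
\]
Since $w_e\neq0$, the space $U$ is also spanned by $f,u,\dots,ut^{e-1}$. Its only element with all exponents at least $e$ and with top term $t^{d+e}$ is $ut^e$. Hence
\[
I+e\subset\{0\}\cup I\cup\dots\cup(I+e-1).
\]
If $I$ were nonempty, these inclusions would give $\min I=0$ and $\max I=-e$. So $I=\emptyset$.

Let $\rho:S\to\bigoplus_{0\leq k<d}t^kD(K^-)$ be the remainder modulo $uS$. It is right $D(K^-)$-linear. Since $I=\emptyset$, it preserves the property of having coefficients in $D_\emptyset$. From $\rho(f)=0$ we get $\rho(a')=\rho(bt^\nu)\lambda$. As $\lambda\notin D_\emptyset$, both remainders vanish. So $a',b\in uS$, which contradicts \eqref{lowest}.
\end{proof}

\begin{proposition}\label{euclid}
For each $r\in D(\Gamma)\setminus\cR$ there is $q\in\cR$ with $v(r-q)<0$. If $r$ is supported in one coset of a convex subgroup, then $q$ can be chosen with support in that coset.
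\end{proposition}
\begin{proof}
We use induction on $o(r)$. Since $r\notin\Gamma D(\Lambda)$, Lemma~\ref{descent} provides a level. After left multiplication by a group element, we may assume that $r\in D(K^+)$. We will find $q$ in $D(K^+)$. This gives the claim on supports, because $r$ has at least two nonzero components $r_k$.

Suppose first that all $r_k$ belong to $\cR$. Then $r$ is not integral at this level. Apply Lemma~\ref{generic} to $r$, and take $q=t^\nu\lambda$ with $\nu$ large and negative. Then $m(r-q)<0$. The lowest component of $r-q$ is $-q$, and $v(-q)=0$. So $v(r-q)<0$ by \eqref{vstep}.

Otherwise let $k$ be least with $r_k\notin\cR$. Since $o(r_k)<o(r)$, there is $q_k\in\cR$, supported in $t^kK^-$, with $v(r_k-q_k)<0$. The element
\[
a=r-\sum_{i<k}r_i-q_k
\]
has lowest component $r_k-q_k$. Apply Lemma~\ref{generic} to $a$, with $\nu$ large and positive. Then $a-t^\nu\lambda$ has the same lowest component, and $m(a-t^\nu\lambda)\leq0$. By \eqref{vstep}, the element $q=\sum_{i<k}r_i+q_k+t^\nu\lambda$ of $\cR$ has the required property.
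\end{proof}

\begin{lemma}\label{triangular}
Let $\mathcal O$ be a subring of a division ring $D$, and let $\chi:D^\times\to\mathbb R$ be a homomorphism that maps $\mathcal O\setminus\{0\}$ into a well-ordered set. Suppose that for each $r\in D\setminus\mathcal O$ there is $q\in\mathcal O$ with $\chi(r-q)<0$. If a matrix $T$ over $\mathcal O$ is invertible over $D$, then $\Det T$ is represented by an element of $\mathcal O$.
\end{lemma}
\begin{proof}
Let $f$ be a nonzero entry of the first row with least $\chi(f)$, and let $h$ be another nonzero entry of that row. Apply the hypothesis to $f^{-1}h$. We get $q\in\mathcal O$ such that either $h-fq=0$ or $\chi(h-fq)<\chi(f)$. So finitely many elementary column operations over $\mathcal O$ leave a single nonzero entry in the first row. Continuing, we make $T$ triangular over $\mathcal O$, up to a permutation of the columns.
\end{proof}

\section{The Determinant Conjecture}

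\begin{proof}[Proof of Theorem B]
Since $T$ is invertible over $\C\ser G$, it is invertible over the division subring $D(G)$. Let $r\in D(G)^\times$ represent $\Det T$. It also represents the determinant of $T$ over $D(\Gamma)$.

For every orbit $\cP$, Proposition~\ref{euclid} lets us apply Lemma~\ref{triangular} to $\cR$ and $v_{\cP}$. Hence $v_{\cP}(r)\geq0$. The support of $r$ lies in $G$, so $\ell_\Lambda(r)=c(r)$. Write $\delta(\cP)\ge0$ for the common defect of the primes in $\cP$. Theorem~\ref{DinL} and Proposition~\ref{formula} give
\[
\log\Delta(T)=\log\Delta(r)=\log|c(r)|+\sum_{\cP}\delta(\cP)\,v_{\cP}(r)\geq\log|c(r)|.
\]
This is \eqref{main}.

Now let $T$ have entries in $\Z G$. We apply Lemma~\ref{triangular} to $\Z\ser G\subset\mathbb Q\ser G$, with $\chi=\log|c|$. Given $r\in\mathbb Q\ser G\setminus\Z\ser G$, let $x$ be the least group element whose coefficient is not an integer. Let $q$ agree with $r$ below $x$, vanish above $x$, and have the nearest integer as its coefficient at $x$. Then $|c(r-q)|\leq1/2$. So $\Det T$ is represented by a nonzero element of $\Z\ser G$, and $c(\Det T)$ is a nonzero integer.

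Thus $\Delta(T)\geq1$ for every matrix over $\Z G$ that is invertible over $D(G)$. Lemma~\ref{minor} gives $\detp(T)\geq1$ for every nonzero matrix over $\Z G$, and $\detp(0)=1$.
\end{proof}

\begin{proof}[Proof of Corollary C]
We may assume that the group $G$ is finitely generated. By the chain rule, all slopes of its elements then lie in a finitely generated subgroup $\Sigma\cong\Z^d$ of the positive reals. Give $\Sigma$ a lexicographic order.

For $g\neq1$, let $[0,x_g]$ be the longest initial interval that $g$ fixes pointwise, and let $s_g\in\Sigma\setminus\{1\}$ be the right slope of $g$ at $x_g$. Call $g$ positive if $s_g$ is positive in $\Sigma$. Products of positive elements are positive, and $s_g$ is invariant under conjugation. So $G$ is an ordered group.

Let $\Sigma^-\subset\Sigma^+$ be the jump of $\Sigma$ determined by $s_g$. The jump of $G$ determined by $g$ consists of the groups $H^\pm$ of elements that fix $[0,x_g]$ pointwise and whose right slope at $x_g$ lies in $\Sigma^\pm$. Hence $H^+/H^-$ embeds in $\Sigma^+/\Sigma^-\cong\Z$, and Theorem B applies.
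\end{proof}

\end{document}
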